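\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathbb W}
\newcommand{\I}{\mathbb I}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bM}{\overline M}
\newcommand{\bchi}{\overline\chi}

\begin{document}

\title{Sharpness and continuity of the phase transition\\ of the $\Phi^4_3$ field on the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

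\begin{abstract}
We consider the continuum $\Phi^4_d$ field, $d=2,3$, in infinite volume and at arbitrary coupling. We first prove that its phase transition is sharp. Above a critical value of the mass parameter the correlations decay exponentially, and below the same value the spontaneous magnetization is positive. For $d=3$ we then prove that the spontaneous magnetization is a continuous function of the mass parameter, so that it vanishes at the critical point. On the lattice, continuity is proved with finite energy arguments whose constants degenerate with the mesh. We replace them by the Lee--Yang theorem and by a surgery on Symanzik paths, performed at a random time, whose entropy cost is bounded on average uniformly in the cutoffs. As applications, we show that the critical $\Phi^4_3$ field is massless and mixing, and that the stochastic quantization equation has several invariant measures at every point below the critical one.
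\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations and setting}

This paper is about the nature of the phase transition of the stochastic quantization equation
\begin{equation}\label{eq:SPDE}
\partial_t\varphi=\Delta\varphi-a\varphi-\lambda\varphi^3+\infty\cdot\varphi+\sqrt2\,\dot W\qquad\text{on }\R^d,\quad d\in\{2,3\},
\end{equation}
and of its equilibrium states, the $\Phi^4_d$ measures. The coupling $\lambda>0$ is arbitrary and fixed, and $a\in\R$ plays the role of the temperature.

These measures are defined as limits. Let $\Lambda=(\eps\Z/L\Z)^d$, where $\eps\le\frac12$ is a power of $2$ and $L\geq2$ is an integer, and write $\int f=\eps^d\sum_{x\in\Lambda}f(x)$. For an external field $h\geq0$ let
\begin{equation}\label{eq:lattice}
\nu_{a,h}(\dd\varphi)\propto\exp\Big(-\int\Big[\frac12\varphi(-\Delta_\eps\varphi)+\frac{a+c_\eps}2\varphi^2+\frac\lambda4\varphi^4-h\varphi\Big]\Big)\prod_{x\in\Lambda}\dd\varphi_x .
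\end{equation}
Here $\Delta_\eps$ is the nearest neighbour Laplacian and $c_\eps=-3\lambda C_\eps(0)+6\lambda^2\int C_\eps^3$ is the usual counterterm, $C_\eps$ being the kernel of $(1-\Delta_\eps)^{-1}$ on $\eps\Z^d$. The magnetization, the two-point function and the susceptibility are
\[
M(a,h)=\av{\varphi_0}_{a,h},\qquad S_a(x)=\av{\varphi_0\varphi_x}_{a,0},\qquad\chi(a)=\int S_a .
\]
We fix any sequence of cutoffs with $\eps_n\to0$ and $L_n\to\infty$, and we mark the corresponding objects by the index $n$. After passing to a subsequence (see Lemma \ref{lem:apriori}), the limits
\[
\bchi(a)=\lim_n\chi_n(a)\in(0,\infty],\qquad\bM(a,h)=\lim_nM_n(a,h)<\infty
\]
exist for all $a\in\R$ and $h>0$. The critical point and the spontaneous magnetization of the continuum theory are
\[
a_c=\inf\{a:\bchi(a)<\infty\},\qquad M^*(a)=\lim_{h\downarrow0}\bM(a,h).
\]
A \emph{zero-field state at $a$} is a weak limit point, on $\mathcal S'(\R^d)$, of measures $\nu_{n,a_n,0}$ with $a_n\to a$. In such a state we denote by $\overline\varphi$ the spatial mean of the field (see Section \ref{sec:notation}).

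If $\eps_n\to0$ fast enough, one obtains the infinite volume limits of the continuum measures on tori. For these, $a_c>-\infty$ by the theorems of Glimm, Jaffe and Spencer \cite{GJS} for $d=2$ and of Fr\"ohlich, Simon and Spencer \cite{FSS} for $d=3$ (see also \cite{CGW}). We assume throughout that the sequence is such that $a_c>-\infty$.

The results just quoted give $M^*(a)>0$ for very negative $a$. On the other side, the approach to $a_c$ from above was studied in \cite{GJ74,MR,BFSo}. This leaves two questions. Is there an intermediate phase, with infinite susceptibility and no magnetization? Does the magnetization jump at the transition?

For lattice models the answers are known. Sharpness is due to Aizenman, Barsky and Fern\'andez \cite{ABF} (see also \cite{DCT}). Continuity in three dimensions is due to Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} for the Ising model (see \cite{Raoufi} for the other temperatures), and to Gunaratnam, Panagiotis, Panis and Severo \cite{GPPS} for the lattice $\varphi^4$ model. These theorems concern a fixed mesh, while in the definition of $M^*$ the mesh is removed before the field.

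In the continuum, Bauerschmidt, Dagallier and Weber \cite{BDW} proved that for $d=2$ equation \eqref{eq:SPDE} has a unique invariant measure when $a>a_c$. They state the expectation that for $a<a_c$ there are two invariant measures with opposite magnetization, and they point out that sharpness has not been established in the continuum limit. For $d=3$, uniqueness is proved at small coupling in \cite{DHYZ}. We are not aware of any earlier proof that $M^*(a_c)=0$ in the continuum.

Our main results are the following.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $d\in\{2,3\}$ and $\lambda>0$.
\begin{enumerate}
\item If $a>a_c$, then $M^*(a)=0$, and $\limsup_n\int e^{\theta|x|}S_{n,a}(x)<\infty$ for some $\theta>0$.
\item If $a<a_c$, then $M^*(a)^2\geq\frac{2}{3\lambda}(a_c-a)$. Moreover $\bM(a_c,h)^3\geq\frac{2h}{3\lambda}$ for all $h>0$.
\item If $a<a_c$, then every zero-field state at $a$ has long-range order: $\E[\overline\varphi^2]\geq\frac2{3\lambda}(a_c-a)$.
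\end{enumerate}
\end{theorem}

\begin{theorem}[Continuity]\label{thm:cont}
Let $d=3$ and $\lambda>0$. The function $M^*$ is continuous on $\R$. In particular
\[
M^*(a_c)=0 .
\]
Moreover, for every $a\in\R$, every zero-field state at $a$ satisfies $\E[\overline\varphi^2]=M^*(a)^2$.
\end{theorem}

In Section \ref{sec:critical} we deduce that the critical $\Phi^4_3$ field is mixing, has no mass gap, and is not changed by an infinitesimal external field. In Section \ref{sec:SPDE} we deduce the non-uniqueness expected in \cite{BDW}, in both dimensions. The resulting picture is as follows.
\begin{center}
\begin{tabular}{c|c|c|c}
 & $a<a_c$ & $a=a_c$ & $a>a_c$\\ \hline
$d=3$ & $M^*>0$ & $M^*=0$, no mass gap & $M^*=0$, exponential decay\\
$d=2$ & $M^*>0$ & not decided here & $M^*=0$, exponential decay
\end{tabular}
\end{center}
We do not prove continuity for $d=2$ (see Remark \ref{rmk:d2}).

\subsection{Discussion of the ideas of the proofs}

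\subsubsection{Sharpness}

Point 2 of Theorem \ref{thm:sharp} is a short consequence of \cite{ABF}, once the right parameter is varied. We apply the Ising inequality of \cite{ABF} to the individual spins of the Simon--Griffiths approximation \cite{SG}. In the limit only the couplings inside the blocks contribute, and they produce a derivative with respect to $a$ with the coefficient $3\lambda$, which does not involve $\eps$. Integration gives
\[
h\,\chi\big(a+\tfrac32\lambda M(a,h)^2\big)\leq M(a,h)\leq h\,\chi(a)
\]
on every lattice. The exponential decay comes from a differential inequality of the type used by Glimm and Jaffe \cite{GJ74}, started at infinite mass with the help of \cite{BD}.

\subsubsection{Continuity}

We compare two estimates on the field needed to sustain a given magnetization at the parameter $a_0+t$, for small $t$.

\paragraph{An averaged entropy estimate.} Suppose that the squared magnetization exceeds the values of $S_a$ at large distances. We prove that the field is then at least $\kappa t$, with $\kappa>0$ independent of the cutoffs (Proposition \ref{prop:key}). The point is to show that
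\[
D(y)=\av{\varphi_0\varphi_y}_{a,h}-\av{\varphi_0\varphi_y}_{a,0}
\]
cannot be small at $y=0$ unless it is small at large $y$. On a fixed lattice this principle goes back to Lebowitz \cite{Leb77}, and in \cite{ADS,GPPS} steps of this kind are carried out by local modifications of bounded cost. The bounds on these costs degenerate as $\eps\to0$.

Bignamini, De Vecchi and Villanueva Mariz \cite{BDV} met a similar obstacle in their proof of Gibbs uniqueness for continuum fields on the line. In \cite[Section 12]{BDV}, the uniform bound of the lattice theory is replaced by a bound on the relative entropy of a localized surgery. That bound holds only on average, and it uses only moments and an integrated estimate of a harmonic measure. In \cite[Subsection 4.2]{BDV}, boundary terms which cannot be controlled for a fixed interval are controlled by averaging over the position of the boundary.

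Our argument resembles both devices. We write $D(y)$ as the weight of a path started at $y$ in a random killing potential. We cut the path from $0$ at a uniformly distributed time, and compare its continuation with a new path started at the cut. The mean cost is controlled by the local integral of $S_a^2$, which is bounded uniformly in $\eps$ because $d<4$.

\paragraph{Saturation and analyticity.} In the other direction, for every $s>0$ the field $st$ restores the whole magnetization $M^*(a_0)$ as $t\downarrow0$ (Lemma \ref{lem:saturation}). For $s>M^*(a_0)$ this follows from the GHS inequality, read as a Burgers inequality as in \cite{New86}. The Lee--Yang theorem extends it to all $s>0$. A similar use of analyticity, for boundary fields, appears in \cite{MMP}.

If $M^*$ had a jump at $a_0$, the infrared bound would make the first estimate applicable, and the two would contradict each other. No uniqueness theorem for infinite clusters is needed.

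\section{Notation and basic definitions}\label{sec:notation}

\paragraph{Notation.}
\begin{itemize}
\item We write $\varphi(f)=\int f\varphi$, and convolutions are taken with respect to $\int$. Points of $\Lambda$ are represented in $(-L/2,L/2]^d$, and fields are extended periodically.
\item For $V:\Lambda\to[0,\infty)$, the expectation $\av\cdot^V_{a,h}$ is defined by \eqref{eq:lattice} with $a+V(x)$ in place of $a$. When $a$ and $h$ are fixed we set $u_V(x)=\av{\varphi_x}^V_{a,h}$.
\item For $k\in(2\pi/L)\Z^d\cap(-\pi/\eps,\pi/\eps]^d$ we set $\widehat S_a(k)=\int e^{-ik\cdot x}S_a(x)\geq0$, and
\[
\rho(a,\delta)=L^{-d}\sum_{|k|\leq\delta}\widehat S_a(k).
\]
\item A constant is called \emph{uniform} if it does not depend on $\eps$ and $L$.
\end{itemize}

\paragraph{Known results.} We use the following facts.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} \emph{Correlation inequalities} \cite{SG,GJbook}. The moments of $\av\cdot^V_{a,h}$ are nonnegative, nondecreasing in $h\geq0$, and nonincreasing in $a$ and $V$ (Griffiths). The FKG inequality holds. The third cumulants are nonpositive (GHS). For $h=0$ the fourth cumulants are nonpositive (Lebowitz).
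\item\label{K2} \emph{Lee--Yang theorem} \cite{SG}. The partition function vanishes only for imaginary $h$. By its Hadamard factorization, $M(a,\cdot)$ is analytic with positive real part on $\{\operatorname{Re}h>0\}$.
\item\label{K3} \emph{Infrared bound} \cite{FSS}. For $k\neq0$ we have $\widehat S_a(k)\leq\frac{\pi^2}4|k|^{-2}$.
\item\label{K4} \emph{Large mass} \cite[Proposition 4.1]{BD}, based on \cite{BFSo}. There are $a_1\geq1$ and $\varpi\in L^1([a_1,\infty))$, independent of the cutoffs, such that $|\chi(a)-1/a|\leq\varpi(a)$ for $a\geq a_1$.
\item\label{K5} \emph{Ultraviolet stability} (\cite{GH} for $d=3$, \cite{SZZ} for $d=2$). For every $a\in\R$ and $f\in C_c^\infty(\R^d)$, the variance $\av{\varphi(f)^2}_{a,0}$ is uniformly bounded.
\end{enumerate}
The counterterms in these references differ from $c_\eps$ by uniformly bounded amounts. This does not affect \ref{K4} and \ref{K5}, by monotonicity in $a$.

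By \ref{K1}, the function $M(a,\cdot)$ is concave on $[0,\infty)$, and
\begin{equation}\label{eq:basic}
M\leq h\chi,\qquad0\leq-\partial_aM\leq M\partial_hM\leq M^2/h,\qquad0\leq-\partial_aS_a\leq S_a*S_a .
\end{equation}
In particular $1/\chi$ is nondecreasing and $1$-Lipschitz. By \ref{K4} we can fix $a_2\geq2$ such that
\begin{equation}\label{eq:a2}
1/(2a_2)\leq\chi(a_2)\leq1\qquad\text{for all cutoffs.}
\end{equation}
Applying \ref{K5} to a nonnegative bump function supported in $\{|x|\leq\frac12\}$, we see that $\rho(a,1)$ is uniformly bounded for each $a$.

\paragraph{Zero-field states.} By \ref{K3} and \ref{K5} zero-field states exist, and they are translation invariant. Their second moments are the limits of those on the lattice, because the Lebowitz inequality bounds the fourth moments. Hence their spectral measure is the vague limit of $L_n^{-d}\sum_k\widehat S_{n,a_n}(k)\delta_k$ along the corresponding subsequence.

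Let $f\in C_c^\infty(\R^d)$ have integral one, and let $f_R=R^{-d}f(\cdot/R)$. The spatial mean $\overline\varphi$ is the $L^2$ limit of $\varphi(f_R)$ as $R\to\infty$. The number $\E[\overline\varphi^2]$ is the mass of the spectral measure at the origin.

\part{Estimates uniform in the cutoffs}

In this part the lattice is fixed.

\section{The random walk representation}

\subsection{Weights of paths}

Let $X$ be the continuous time random walk on $\Lambda$ with generator $\Delta_\eps$. Let $\W_x$ be the measure on finite paths obtained by integrating over $t>0$ the law of $X|_{[0,t]}$ started at $x$. A path $\omega$ has a duration $|\omega|$, an endpoint $\omega_*$, and a local time $\ell_\omega(y)=\eps^{-d}\int_0^{|\omega|}\I_{\{\omega_t=y\}}\dd t$. Its weight is
\[
z^V_h(\omega)=\exp\Big(-\int\big[(a+c_\eps+V)\ell_\omega+\lambda\ell_\omega^2\big]\Big)\,\Big\langle\exp\Big(-\lambda\int\ell_\omega\varphi^2\Big)\Big\rangle^V_{a,h}.
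\]
We omit the superscript when $V=0$. The next lemma is the Symanzik representation of \cite{BFSp} (see also \cite{FFS}). We recall the proof in order to fix the constants.

\begin{lemma}\label{lem:walk}
Let $V,W\geq0$ and $h\geq0$. Then
\begin{gather}
\av{\varphi_x\varphi(f)}^V_{a,0}=\int z_0^V(\omega)f(\omega_*)\,\W_x(\dd\omega),\qquad u_V(x)=h\int z_h^V\,\dd\W_x,\label{eq:rep}\\
z_h^V(\gamma\circ\omega)=z_h^V(\gamma)\,z_h^{V+2\lambda\ell_\gamma}(\omega),\label{eq:split}\\
z_h^V(\omega)\leq z_0^V(\omega),\qquad z_h^{V+W}(\omega)\geq e^{-\int W\ell_\omega}z_h^V(\omega),\label{eq:mono}
\end{gather}
where $\gamma\circ\omega$ denotes concatenation.
\end{lemma}

\begin{proof}
Let $\ell_t$ be the local time of $X|_{[0,t]}$ and put $w_t=\exp(-\int[(a+c_\eps+V)\ell_t+\lambda\ell_t^2+\lambda\ell_t\varphi^2])$. For a polynomial $F$ of the field,
\begin{align*}
\frac{\dd}{\dd t}\E_x\av{w_t\varphi_{X_t}F}^V_{a,h}
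&=\E_x\big\langle w_t\big(\Delta_\eps\varphi-(a+c_\eps+V+2\lambda\ell_t)\varphi-\lambda\varphi^3\big)_{X_t}F\big\rangle^V_{a,h}\\
&=-\E_x\big\langle w_t\big(hF+\eps^{-d}\partial F/\partial\varphi_{X_t}\big)\big\rangle^V_{a,h},
\end{align*}
where the second line is an integration by parts in $\varphi_{X_t}$. Since $\int\ell_t^2\geq t^2/L^d$, the differentiated quantity tends to zero as $t\to\infty$. Integrating in $t$ gives \eqref{eq:rep}, with $F=\varphi(f)$ and $h=0$ for the first identity and with $F=1$ for the second.

Identity \eqref{eq:split} follows from $\ell_{\gamma\circ\omega}=\ell_\gamma+\ell_\omega$. Finally,
\[
\log\Big\langle e^{-\lambda\int\ell\varphi^2}\Big\rangle^V_{a,h}=-\lambda\int_0^1\Big(\int\ell(y)\av{\varphi_y^2}^{V+2s\lambda\ell}_{a,h}\Big)\dd s .
\]
By \ref{K1} this is nonincreasing in $h$ and nondecreasing in $V$, which gives \eqref{eq:mono}.
\end{proof}

By \eqref{eq:rep}, \eqref{eq:mono} and \ref{K1}, for $f\geq0$ we have
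\begin{equation}\label{eq:green}
\int z_h^V(\omega)f(\omega_*)\,\W_x(\dd\omega)\leq(S_a*f)(x).
\end{equation}
For $h>0$ we have $0<u_V\leq M$, and $\mathsf P^V_x=hu_V(x)^{-1}z_h^V\,\W_x$ is a probability measure. The Markov property of $X$ and \eqref{eq:split} give, for $F\geq0$,
\begin{equation}\label{eq:initial}
\mathsf E^V_x\int_0^{|\omega|}F(\omega|_{[0,t]})\,\dd t=\frac1{u_V(x)}\int F(\gamma)\,z_h^V(\gamma)\,u_{V+2\lambda\ell_\gamma}(\gamma_*)\,\W_x(\dd\gamma).
\end{equation}
Together with \eqref{eq:green}, this bounds the mean local time:
\begin{equation}\label{eq:occupation}
\mathsf E^V_x[\ell_\omega(y)]\leq\frac M{u_V(x)}S_a(x-y).
\end{equation}

\begin{lemma}\label{lem:jensen}
Let $h>0$, $V,W\geq0$, $x\in\Lambda$, and put $r=u_V(x)/M$. Then
\[
u_{V+W}(x)/M\geq r\exp\big(-(S_a*W)(x)/r\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:rep} and \eqref{eq:mono}, $u_{V+W}(x)\geq u_V(x)\,\mathsf E^V_x[e^{-\int W\ell_\omega}]$. Now apply the Jensen inequality and \eqref{eq:occupation}.
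\end{proof}

\begin{lemma}\label{lem:resolvent}
For $t\geq0$ there is a function $G_{a,t}\geq0$ on $\Lambda$ such that
\[
G_{a,t}\leq\min\{S_a,S_{a+t}\},\qquad S_a\leq G_{a,t}+t\,G_{a,t}*S_a .
\]
\end{lemma}

\begin{proof}
Define $G_{a,t}$ by $\int fG_{a,t}=\int e^{-t|\omega|}z_0(\omega)f(\omega_*)\W_0(\dd\omega)$. The first bound follows from \eqref{eq:rep} and from \eqref{eq:mono} with $W\equiv t$. For the second, insert $1=e^{-t|\omega|}+\int_0^{|\omega|}te^{-ts}\dd s$ in \eqref{eq:rep}, split the path at time $s$ by \eqref{eq:split}, and apply \eqref{eq:green} to its second part.
\end{proof}

\subsection{A priori estimates}

\begin{lemma}\label{lem:level}
There is an absolute constant $C_0$ such that, if $\rho(a,\delta)\leq\vartheta'<\vartheta$, then
\begin{equation}\label{eq:level}\int S_a^2\,\I_{\{S_a>\vartheta\}}\leq C_0\,\delta^{d-4}(1-\vartheta'/\vartheta)^{-2}.
\end{equation}
In particular, for every $a_0$ there is a uniform constant $B=B(a_0)$ such that
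\begin{equation}\label{eq:B}
\int S_a^2\,\I_{\{S_a>B\}}\leq B,\qquad a\geq a_0 .
\end{equation}
\end{lemma}

\begin{proof}
Split $S_a=S^{\rm lo}+S^{\rm hi}$ into the Fourier modes $|k|\leq\delta$ and $|k|>\delta$. Then $|S^{\rm lo}|\leq\vartheta'$, so that $S^{\rm hi}\geq(1-\vartheta'/\vartheta)S_a$ on $\{S_a>\vartheta\}$. By \ref{K3},
\[
\int(S^{\rm hi})^2\leq\frac{\pi^4}{16}L^{-d}\sum_{|k|>\delta}|k|^{-4}\leq C_0\delta^{d-4},
\]
which proves \eqref{eq:level}. For \eqref{eq:B} at $a=a_0$, take $\delta=1$, let $\vartheta'$ be a uniform bound for $\rho(a_0,1)$, and put $B=\max\{2\vartheta',4C_0\}$. The left-hand side of \eqref{eq:B} is nonincreasing in $a$.
\end{proof}

Let $P(a,h)$ be $L^{-d}$ times the logarithm of the partition function of \eqref{eq:lattice}, and let
\[
q(a,h)=P(a,h)-P(a,0)=\int_0^hM(a,h')\,\dd h'\in[0,hM(a,h)].
\]

\begin{lemma}\label{lem:apriori}
For every $a$ and $h$, the magnetization $M(a,h)$ is uniformly bounded. Every sequence of cutoffs has a subsequence along which $1/\chi$ converges locally uniformly on $\R$ and $M$ converges locally uniformly on $\R\times(0,\infty)$.
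\end{lemma}

\begin{proof}
Let $\sigma=(a_2-a)_+$ and $B=B(a-\sigma)$. The function $P$ is jointly convex. Also $q(a+\sigma,2h)\leq2h^2$ by \eqref{eq:basic} and \eqref{eq:a2}, and $\partial_aP(a,0)=-\frac12S_a(0)$. Therefore
\begin{align*}
q(a,h)&\leq\tfrac12P(a-\sigma,0)+\tfrac12P(a+\sigma,2h)-P(a,0)\\
&\leq h^2+\frac\sigma4\big(S_{a-\sigma}(0)-S_{a+\sigma}(0)\big)\leq h^2+\frac{\sigma^2}2\int S_{a+\sigma}S_{a-\sigma},
\end{align*}
where the last step is Lemma \ref{lem:resolvent}. By \eqref{eq:B}, the last integral is at most $B\chi(a+\sigma)+B\leq2B$. Since $M(a,h)\leq q(a,h+1)$, the first assertion follows. The second follows from \eqref{eq:basic}, \eqref{eq:a2} and the Arzel\`a--Ascoli theorem.
\end{proof}

\section{Two consequences of the Ising approximation}

\subsection{Blocks with missing spins}

Attach to each $x\in\Lambda$ a block of $N$ spins $\sigma_i=\pm1$, and let $s_x$ be their sum. Put
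\[
\varphi^N_x=bN^{-3/4}s_x,\qquad b=(3\lambda\eps^d)^{-1/4}.
\]
Let $Q(\varphi)=\frac12\int[\varphi(-\Delta_\eps\varphi)+(a+c_\eps)\varphi^2]$, and give the spins the weight
\begin{equation}\label{eq:Ising}
\exp\Big(\sum_x\frac{s_x^2}{2N}-Q(\varphi^N)+h\int\varphi^N\Big).
\end{equation}
The couplings inside a block equal $N^{-1}+O(N^{-3/2})$. Hence, for large $N$, this is a ferromagnetic Ising model on a transitive weighted graph $\mathcal G$, with a constant field $H$ proportional to $h$. For $K\subset\mathcal G$, the model on $\mathcal G\setminus K$ is obtained by setting $\sigma_i=0$ for $i\in K$. We associate with $K$ the function
\[
V_K(x)=\frac{\#\{i\in K:\ i\text{ belongs to the block of }x\}}{b^2\eps^d\sqrt N}.
\]

\begin{lemma}\label{lem:SG}
If $V_{K_N}\to V$ pointwise as $N\to\infty$, with $V$ finite, then all moments of $\varphi^N$ in the model on $\mathcal G\setminus K_N$ converge to those of $\av\cdot^V_{a,h}$.
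\end{lemma}

\begin{proof}
Consider $N'$ spins with sum $s$ and weight $e^{s^2/(2N')}$. By \cite{SG}, the variable $\xi=s/N'^{3/4}$ converges in law to the density proportional to $e^{-\xi^4/12}$, and $\E e^{c\xi^2}$ remains bounded for every $c$. If $k$ spins of the block of $x$ are missing and $N'=N-k$, then
\[
\frac{s_x^2}{2N}=\frac{s_x^2}{2N'}-\frac{k\,s_x^2}{2NN'}=\frac{s_x^2}{2N'}-\frac N{N'}\,\frac{\eps^d}2V_{K_N}(x)(\varphi_x^N)^2 .
\]
It remains to note that $N'/N\to1$ and $1/(12b^4)=\eps^d\lambda/4$.
\end{proof}

\subsection{A self-consistent bound for the magnetization}

\begin{proposition}\label{prop:hartree}
For all $a\in\R$ and $h>0$ we have $M(a,h)\geq h\,\chi\big(a+\frac32\lambda M(a,h)^2\big)$.
\end{proposition}

\begin{proof}
We use the differential inequality of \cite{ABF}. Consider an Ising model on a finite torus of any dimension, with weight $\exp(\beta\sum_{\{i,j\}}J_{ij}\sigma_i\sigma_j+H\sum_i\sigma_i)$, where $J\geq0$ is translation invariant and $H\geq0$. Then $\mathsf m=\av{\sigma_i}$ satisfies
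\begin{equation}\label{eq:ABF}
\mathsf m\leq H\partial_H\mathsf m+\mathsf m^3+\mathsf m^2\big(\beta\partial_\beta\mathsf m+H\partial_H\mathsf m\big).
\end{equation}
For $N=(L/\eps)^j$, the model \eqref{eq:Ising} is of this form on a torus of dimension $d+j$, with $\beta=1$.

Let $M^N=\av{\varphi_0^N}=bN^{1/4}\mathsf m$. Up to a constant, the pair interaction equals $\frac{\sqrt N}{2b^2}\sum_x(\varphi^N_x)^2-Q(\varphi^N)$. So \eqref{eq:ABF} reads
\[
M^N\leq h\partial_hM^N+\frac{(M^N)^2}{b^2\sqrt N}\Big[\frac{\sqrt N}{2b^2}\sum_x\operatorname{Cov}\big(\varphi_0^N,(\varphi_x^N)^2\big)+O(1)\Big],
\]
where $O(1)$ is bounded in $N$ by Lemma \ref{lem:SG}. We let $N\to\infty$. Since $b^{-4}=3\lambda\eps^d$ and $-\partial_aM=\frac12\int\operatorname{Cov}(\varphi_0,\varphi_x^2)$, we obtain
\begin{equation}\label{eq:PDI}
M\leq h\,\partial_hM-3\lambda M^2\,\partial_aM .
\end{equation}

The map $M(a,\cdot)$ is a diffeomorphism of $[0,\infty)$. Let $\eta(a,\cdot)$ be its inverse and put $R(a,m)=\eta(a,m)/m$. This function extends continuously to $m=0$, with value $1/\chi(a)$. Since $\partial_hM=1/\partial_m\eta$ and $-\partial_aM=\partial_a\eta/\partial_m\eta$, inequality \eqref{eq:PDI} becomes
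\[
\partial_mR\leq3\lambda m\,\partial_aR .
\]
Thus $s\mapsto R(a+\frac32\lambda(m^2-s^2),s)$ is nonincreasing on $[0,m]$. Comparing its values at the endpoints gives $R(a,m)\leq1/\chi(a+\frac32\lambda m^2)$, which is the claim for $m=M(a,h)$.
\end{proof}

\subsection{A representation with a random mass}

Recall that $D(y)=\av{\varphi_0\varphi_y}_{a,h}-S_a(y)$.

\begin{proposition}\label{prop:randommass}
For $a\in\R$ and $h>0$ there is a random function $\mathsf V:\Lambda\to[0,\infty)$ such that
\[
D(y)=M\,\E[u_{\mathsf V}(y)]\quad\text{and}\quad\E[\mathsf V(y)]\leq3\lambda S_a(y),\qquad y\in\Lambda .
\]
\end{proposition}

\begin{proof}
We use random currents \cite{Aiz} for the model \eqref{eq:Ising}. Let $\mathbf n$ be a current on $\mathcal G$ together with a ghost vertex carrying the field $H$, and let $\mathbf n'$ be a current on $\mathcal G$ alone. We denote by $w$ their weights, and by $\partial\mathbf n$, $\partial\mathbf n'$ their sources in $\mathcal G$. Fix a spin $i$ in the block of $0$. Let $\mathcal C$ be the set of spins connected to $i$ by edges of $\mathcal G$ on which $\mathbf n+\mathbf n'>0$, the ghost edges not being used. For $A\subset\mathcal G$ and an event $\mathcal E$ put
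\[
Z_A(\mathcal E)=\sum_{\partial\mathbf n=A,\ \partial\mathbf n'=\emptyset}w(\mathbf n)w(\mathbf n')\I_{\mathcal E}\Big/\sum_{\partial\mathbf n=\partial\mathbf n'=\emptyset}w(\mathbf n)w(\mathbf n').
\]
The total mass of $Z_A$ is $\av{\sigma_A}_H$. For $j\neq i$, the switching lemma for nested graphs \cite[Lemma 2.2]{ADS} states that $\av{\sigma_A}_H\av{\sigma_i\sigma_j}_0=Z_{A\triangle\{i,j\}}(j\in\mathcal C)$.

Let $\PP_N=Z_{\{i\}}/\av{\sigma_i}_H$. Taking $A=\{j\}$ and using transitivity, we get
\begin{equation}\label{eq:switch1}
\PP_N(j\in\mathcal C)=\av{\sigma_i\sigma_j}_0 .
\end{equation}
Taking $A=\emptyset$, we get $\av{\sigma_i\sigma_j}_H-\av{\sigma_i\sigma_j}_0=Z_{\{i,j\}}(j\notin\mathcal C)$. On the event $\{\mathcal C=K\}$, the edges between $K$ and $\mathcal G\setminus K$ carry no current, so the sum factorizes. For $j\notin K$, removing the source $j$ changes only the factor on $\mathcal G\setminus K$. Hence $Z_{\{i,j\}}(\mathcal C=K)=\av{\sigma_j}_{H,\mathcal G\setminus K}Z_{\{i\}}(\mathcal C=K)$, and
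\begin{equation}\label{eq:switch2}
\av{\sigma_i\sigma_j}_H-\av{\sigma_i\sigma_j}_0=\av{\sigma_i}_H\,\E_N\big[\I_{\{j\notin\mathcal C\}}\av{\sigma_j}_{H,\mathcal G\setminus\mathcal C}\big].
\end{equation}
Both \eqref{eq:switch1} and \eqref{eq:switch2} hold trivially for $j=i$.

We sum them over $j$ in the block of $y$. Since the spins of a block are exchangeable, we find
\begin{gather*}
\E_N[V_{\mathcal C}(y)]=b^{-4}\eps^{-d}\av{\varphi_0^N\varphi_y^N}_0=3\lambda\av{\varphi_0^N\varphi_y^N}_0,\\
\av{\varphi_0^N\varphi_y^N}_H-\av{\varphi_0^N\varphi_y^N}_0=M^N\,\E_N\big[\av{\varphi_y^N}_{H,\mathcal G\setminus\mathcal C}\big].
\end{gather*}
By the first identity, the laws of $V_{\mathcal C}$ are tight in $[0,\infty)^\Lambda$. Let $\mathsf V$ be a limit point. The bound on its mean follows from the Fatou lemma. In the second identity we have $0\leq\av{\varphi_y^N}_{H,\mathcal G\setminus\mathcal C}\leq M^N$ by the Griffiths inequality. So we can pass to the limit by Lemma \ref{lem:SG}, the Skorokhod representation and bounded convergence.
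\end{proof}

\section{The averaged entropy estimate}

This section contains the estimate on which Theorem \ref{thm:cont} and point 3 of Theorem \ref{thm:sharp} depend.

\begin{proposition}\label{prop:key}
Let $a_0\in\R$, $T\geq1$, $m>0$ and $0<\vartheta<m^2$. There is a uniform constant $\kappa>0$ with the following property. If $a_0\leq a<a'$ and $0<h\leq1$ satisfy
\[
M(a',h)\geq m\qquad\text{and}\qquad\int S_a\,\I_{\{S_a>\vartheta\}}\leq\frac T2,
\]
then $h\geq\kappa(a'-a)$.
\end{proposition}

We deduce it from a lower bound for $D(0)$.

\begin{lemma}\label{lem:harnack}
Let $a_0,T,m,\vartheta$ be as above. Put $B=B(a_0)$, $\sigma=(a_2-a_0)_+$ and
\[
p=\tfrac12(1-\vartheta/m^2),\qquad\mathcal K=3\lambda B(T+1)+2\lambda B(T+e^{\sigma T}).
\]
If $a\geq a_0$, $M(a,h)\geq m$ and $\int S_a\I_{\{S_a>\vartheta\}}\leq T/2$, then $D(0)\geq m^2p\,e^{-\mathcal K/p}$.
\end{lemma}

\begin{proof}
We write $S=S_a$. Consider three independent random objects: the function $\mathsf V$ of Proposition \ref{prop:randommass}, a path $\omega$ with law $\mathsf P_0$, and a time $\tau$ uniformly distributed on $[0,T]$. Let $\gamma$ be the path $\omega$ stopped at time $\min\{\tau,|\omega|\}$, and let $\mathcal A=\{\tau<|\omega|\}$. Define
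\[
r=\I_{\mathcal A^c}+\I_{\mathcal A}\frac{u_{\mathsf V}(\gamma_*)}M\in(0,1],\qquad A_1=\int\mathsf V\ell_\gamma,\qquad A_2=2\lambda\,\I_{\mathcal A}\,(S*\ell_\gamma)(\gamma_*).
\]
Here $r$ is the relative weight of a new path started at the cut. The variable $A_1$ is the cost of running $\gamma$ in the potential $\mathsf V$, and $A_2$ is the cost of attaching the new path to $\gamma$.

\medskip\noindent\emph{Step 1: the surgery.} For deterministic $V$, formulas \eqref{eq:rep} and \eqref{eq:initial} give
\begin{equation}\label{eq:cut}
u_V(0)=h\int\Big(1-\frac{|\zeta|}T\Big)_+z_h^V(\zeta)\,\W_0(\dd\zeta)+\frac1T\int_{\{|\zeta|\leq T\}}z_h^V(\zeta)\,u_{V+2\lambda\ell_\zeta}(\zeta_*)\,\W_0(\dd\zeta).
\end{equation}
For $V=0$, the two measures on the right, divided by $M$, are the laws of $\gamma$ on $\mathcal A^c$ and on $\mathcal A$. We compare the case of general $V$ with this one, using $z_h^V\geq e^{-\int V\ell}z_h$ and $u_{2\lambda\ell}\leq M$. This yields
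\[
\frac{u_V(0)}M\geq\E\Big[e^{-\int V\ell_\gamma}\Big(\I_{\mathcal A^c}+\I_{\mathcal A}\frac{u_{V+2\lambda\ell_\gamma}(\gamma_*)}M\Big)\Big].
\]
We apply Lemma \ref{lem:jensen} with $W=2\lambda\ell_\gamma$ and then average over $V=\mathsf V$. By Proposition \ref{prop:randommass}, and since $r\leq1$,
\begin{equation}\label{eq:entropy}
\frac{D(0)}{M^2}\geq\E\big[r\,e^{-(A_1+A_2)/r}\big]\geq\E[r]\,\exp\Big(-\frac{\E[A_1+A_2]}{\E[r]}\Big).
\end{equation}
The second step is the Jensen inequality for the probability measure $\mathbb Q=r\,\PP/\E[r]$. The fraction in the exponent is the relative entropy of $\mathbb Q$ with respect to the measure $e^{-(A_1+A_2)/r}\mathbb Q$. It remains to show that $\E[r]\geq p$ and $\E[A_1+A_2]\leq\mathcal K$.

\medskip\noindent\emph{Step 2: the position of the cut.} If $S(y)\leq\vartheta$, then by the FKG inequality
\[
\E\Big[\frac{u_{\mathsf V}(y)}M\Big]=\frac{D(y)}{M^2}\geq1-\frac{S(y)}{M^2}\geq2p .
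\]
By \eqref{eq:occupation} we have $\E[\ell_\omega]\leq S$, and therefore
\[
\PP\big(\mathcal A\cap\{S(\gamma_*)>\vartheta\}\big)\leq\frac1T\int\E[\ell_\omega]\,\I_{\{S>\vartheta\}}\leq\frac12 .
\]
As $\mathsf V$ is independent of $(\omega,\tau)$, it follows that $\E[r]\geq p$.

\medskip\noindent\emph{Step 3: the mean cost.} Let $S^\sharp=S\,\I_{\{S>B\}}$. Then $S\leq B+S^\sharp$, and $\int SS^\sharp\leq B$ by \eqref{eq:B}. Moreover $\int\ell_\gamma\leq T$ and $\E[\ell_\gamma]\leq S$. By independence,
\[
\E[A_1]\leq3\lambda\int(B+S^\sharp)\,\E[\ell_\gamma]\leq3\lambda B(T+1).
\]
For $A_2$ we use the law of $\gamma$ on $\mathcal A$, as read from \eqref{eq:cut}, together with $u_{2\lambda\ell}\leq M$:
\[
\E[A_2]\leq2\lambda BT+\frac{2\lambda}T\int_{\{|\zeta|\leq T\}}z_h(\zeta)\int_0^{|\zeta|}S^\sharp(\zeta_*-\zeta_t)\,\dd t\;\W_0(\dd\zeta).
\]
We split $\zeta$ at time $t$ by \eqref{eq:split} and apply \eqref{eq:green} to its second part. The path integral is then at most
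\[
\Big(\int SS^\sharp\Big)\int_{\{|\zeta|\leq T\}}z_h\,\dd\W_0\leq Be^{\sigma T}\int e^{-\sigma|\zeta|}z_0(\zeta)\,\W_0(\dd\zeta)\leq Be^{\sigma T}\chi(a+\sigma)\leq Be^{\sigma T},
\]
by \eqref{eq:mono} and \eqref{eq:a2}. Hence $\E[A_1+A_2]\leq\mathcal K$, and the lemma follows from \eqref{eq:entropy}.
\end{proof}

\begin{remark}
Both averages are essential to this proof. The variables $A_1$ and $A_2$ have no uniform almost sure bound, since $S_a(0)$ diverges as $\eps\to0$. Moreover, \eqref{eq:green} controls the position of the path only after integration in time, so Steps 2 and 3 would not be available for a deterministic $\tau$.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By \ref{K1}, the hypotheses of Lemma \ref{lem:harnack} hold at every point of $[a,a']$. Since $\partial_aq=-\frac12D(0)$, we obtain
\[
\tfrac12m^2p\,e^{-\mathcal K/p}(a'-a)\leq q(a,h)-q(a',h)\leq h\,M(a_0,1).
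\]
By Lemma \ref{lem:apriori}, $M(a_0,1)$ is uniformly bounded.
\end{proof}

\part{Main results}

We now return to the sequence $(\eps_n,L_n)$, along which the convergences of Lemma \ref{lem:apriori} hold. Note that $a_c\leq a_2$ by \eqref{eq:a2}.

\section{On sharpness}

\begin{proof}[Proof of Theorem \ref{thm:sharp}, point 2]
The function $1/\bchi$ is $1$-Lipschitz and vanishes below $a_c$, so that $1/\bchi(a)\leq(a-a_c)_+$. Passing to the limit in Proposition \ref{prop:hartree}, we get
\[
h\leq\bM(a,h)\,\Big(a-a_c+\tfrac32\lambda\bM(a,h)^2\Big)_+,\qquad a\in\R,\ h>0 .
\]
In particular the bracket is positive, and the first bound follows by letting $h\downarrow0$. The second bound is the case $a=a_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}, point 1]
Let $a>a_c$. By \eqref{eq:basic} we have $\bM(a,h)\leq h\bchi(a)$, so $M^*(a)=0$.

We take $n$ so large that $\chi_n(a)\leq2\bchi(a)$, and we drop the index. For $0<\theta\leq1$ and $t\geq a$ let
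\[
g(t)=\int(\cosh\theta x_1-1)S_t(x),\qquad I(t)=\int_a^t\chi(s)\,\dd s .
\]
The distance on the circle is at most the distance between lifts, and $S_t$ is even. (When $x_1=L/2$ we use the two lifts $\pm L/2$ with equal weights.) Hence \eqref{eq:basic} gives $-g'\leq(\chi+g)^2-\chi^2$, that is, $(e^{-2I}/g)'\leq e^{-2I}$. Therefore
\begin{equation}\label{eq:g}
\frac1{g(a)}\geq\liminf_{t\to\infty}\frac{e^{-2I(t)}}{g(t)}-\int_a^\infty e^{-2I(t)}\dd t .
\end{equation}

We estimate the two terms. Since $1/\chi$ is $1$-Lipschitz, $e^{-I(t)}\leq(1+\chi(a)(t-a))^{-1}$. So the last integral is at most $1/\chi(a)$, which is uniformly bounded by \eqref{eq:a2}. By \ref{K4}, $e^{-2I(t)}\geq ct^{-2}$ for large $t$, with $c>0$ independent of $n$.

Finally, at the parameter $t$ we have $z_0(\omega)\leq e^{-(t+c_\eps)|\omega|}$. With $\theta_\eps^2=2\eps^{-2}(\cosh\theta\eps-1)\leq2\theta^2$, formula \eqref{eq:rep} gives, for large $t$,
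\[
g(t)\leq\frac1{t+c_\eps-\theta_\eps^2}-\frac1{t+c_\eps},\qquad\text{so that}\qquad\limsup_{t\to\infty}t^2g(t)\leq2\theta^2 .
\]
Thus the right-hand side of \eqref{eq:g} is at least $c/(2\theta^2)-1/\chi(a)$. This exceeds $1$ for some small $\theta$ independent of $n$. The same bound holds in every coordinate direction, and the claim follows with $\theta/\sqrt d$.
\end{proof}

Point 3 follows from point 2 and the next proposition.

\begin{proposition}\label{prop:LRO}
Every zero-field state at $a$ satisfies $\E[\overline\varphi^2]\geq M^*(a')^2$ for all $a'>a$.
\end{proposition}

\begin{proof}
Suppose not, and choose $m>0$, $\vartheta$ and $\vartheta'$ with
\[
\E[\overline\varphi^2]<\vartheta'<\vartheta<m^2<M^*(a')^2 .
\]
By the convergence of the spectral measures, there is $\delta>0$ such that $\rho_n(a_n,\delta)\leq\vartheta'$ for all large $n$ in the subsequence which defines the state. Let $a''=(a+a')/2$. By \eqref{eq:level} and monotonicity, there is $T\geq1$ such that $\int S_{n,a''}\I_{\{S_{n,a''}>\vartheta\}}\leq T/2$ for all large $n$ in this subsequence.

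For every $h\in(0,1]$ we also have $M_n(a',h)\geq m$ for large $n$. Proposition \ref{prop:key} then gives $h\geq\kappa(a'-a'')$, with $\kappa$ independent of $h$. This is false for small $h$.
\end{proof}

\section{On continuity}

\begin{lemma}\label{lem:saturation}
For all $a_0\in\R$ and $s>0$ we have $\lim_{t\downarrow0}\bM(a_0+t,st)=M^*(a_0)$.
\end{lemma}

\begin{proof}
Let $\eta$ be the inverse function used in the proof of Proposition \ref{prop:hartree}. The inequality $-\partial_aM\leq M\partial_hM$ says that $\partial_a\eta(a,m)\leq m$. Hence $M(a_0+t,h+tM(a_0,h))\geq M(a_0,h)$ on every lattice, and the same inequality holds for $\bM$.

Let $s>M^*(a_0)$ and $t>0$. For $h$ small enough we have $h+t\bM(a_0,h)\leq st$, and therefore
\[
M^*(a_0)\leq\bM(a_0+t,st)\leq\bM(a_0,st).
\]
This proves the lemma for $s>M^*(a_0)$.

By \ref{K2} and the Vitali theorem, $\bM(a,\cdot)$ extends to an analytic function with nonnegative real part on the right half-plane. So the functions $s\mapsto\bM(a_0+t,st)$ form a normal family there. As $t\downarrow0$, they converge to the constant $M^*(a_0)$ on a half-line. Hence they converge to this constant on the whole half-plane.
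\end{proof}

\begin{lemma}\label{lem:zeromode}
Let $d=3$. There is an absolute constant $C_1$ such that, for all $a\in\R$ and $\delta>0$,
\[
\limsup_n\ \sup_{a'\geq a}\rho_n(a',\delta)\leq M^*(a)^2+C_1\delta .
\]
\end{lemma}

\begin{proof}
By \ref{K3}, the modes $k\neq0$ contribute at most $C_1\delta$. The mode $k=0$ contributes at most $L^{-3}\chi(a)=\av{Y^2}_{a,0}$, where $Y=L^{-3}\int\varphi$. For $h>0$ we have
\[
\av{e^{hL^3Y}}_{a,0}=e^{L^3q(a,h)}\leq e^{hL^3M(a,h)} .
\]
Thus $\nu_{a,0}(|Y|>M(a,h)+y)\leq2e^{-hL^3y}$ for $y>0$. It follows that $\limsup_n\av{Y^2}_{n,a,0}\leq\bM(a,h)^2$, and we let $h\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
The function $M^*$ is nonincreasing. It is also upper semicontinuous, being the infimum of the continuous functions $\bM(\cdot,h)$. Hence it is continuous from the left.

Suppose that it is not continuous from the right at $a_0$, and let $M_1=\lim_{a\downarrow a_0}M^*(a)$. Choose $\delta,m>0$ and $\vartheta',\vartheta$ such that
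\[
M_1^2+C_1\delta<\vartheta'<\vartheta<m^2<M^*(a_0)^2 .
\]
By Lemma \ref{lem:zeromode} and \eqref{eq:level}, there is $T\geq1$, depending only on $\delta$, $\vartheta'$ and $\vartheta$, such that for every $a>a_0$
\begin{equation}\label{eq:Tuniform}
\int S_{n,a}\,\I_{\{S_{n,a}>\vartheta\}}\leq T/2\qquad\text{for all large }n .
\end{equation}
Let $\kappa$ be given by Proposition \ref{prop:key} for $a_0,T,m,\vartheta$.

By Lemma \ref{lem:saturation} with $s=\kappa/4$, there is $t>0$ such that $h=\kappa t/4$ satisfies $h\leq1$ and $\bM(a_0+t,h)>m$. For large $n$, Proposition \ref{prop:key} applies with $a=a_0+t/2$ and $a'=a_0+t$. It gives $\kappa t/4\geq\kappa t/2$, a contradiction.

So $M^*$ is continuous. It vanishes above $a_c$, and hence also at $a_c$.

Finally, consider a zero-field state at $a$. Proposition \ref{prop:LRO} and Lemma \ref{lem:zeromode} give
\[
M^*(a+t)^2\leq\E[\overline\varphi^2]\leq M^*(a-t)^2,\qquad t>0,
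\]
and the last assertion follows by continuity.
\end{proof}

\begin{remark}\label{rmk:d2}
The assumption $d=3$ is used only in Lemma \ref{lem:zeromode}, through the integrability of $|k|^{-2}$ at the origin. For $d=2$, the same proof gives $M^*(a_c)=0$ as soon as one knows that, for each $\vartheta>0$, the bound \eqref{eq:Tuniform} holds with a single $T$ for all $a>a_c$. We do not know how to prove this. Correlation inequalities and the Lee--Yang theorem alone do not exclude a jump, as the Ising chain with inverse square interaction shows \cite{ACCN}.
\end{remark}

\part{Applications}

\section{The critical $\Phi^4_3$ field}\label{sec:critical}

\begin{corollary}
Let $d=3$ and let $\mu$ be a zero-field state at $a_c$. Then $\mu$ is mixing with respect to translations, and its two-point function has infinite integral. Moreover, if $F$ is a Lipschitz function of finitely many variables $\varphi(f_j)$, with $f_j\in C_c^\infty(\R^3)$, then
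\[
\lim_{h\downarrow0}\limsup_n\big|\av F_{n,a_c,h}-\av F_{n,a_c,0}\big|=0 .
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:cont} and \ref{K3}, the spectral measure of $\mu$ is absolutely continuous. By the Riemann--Lebesgue lemma, the covariance of $\varphi(f)$ with its translates tends to zero. The FKG inequality bounds the covariance of two Lipschitz cylinder functions by the covariance of two linear ones with nonnegative test functions \cite{New80}. This bound passes to the limit, so $\mu$ is mixing.

Let $t>0$ and let $G_n=G_{a_n,t}$ be given by Lemma \ref{lem:resolvent}. Integrating the second inequality of that lemma, we find
\[
\int G_n\geq\frac1{t+1/\chi_n(a_n)}\longrightarrow\frac1t .
\]
For large $n$ we have $G_n\leq S_{n,a_c+t/2}$. So, by point 1 of Theorem \ref{thm:sharp}, no mass of $G_n$ escapes to infinity. Since also $G_n\leq S_{n,a_n}$, the two-point function of $\mu$ has integral at least $1/t$, and $t$ is arbitrary.

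By the FKG inequality there is a coupling $\varphi\leq\varphi'$ of $\nu_{n,a_c,0}$ and $\nu_{n,a_c,h}$. It satisfies $\E|\varphi'(f)-\varphi(f)|\leq M_n(a_c,h)\int|f|$. The last assertion thus follows from $M^*(a_c)=0$.
\end{proof}

\section{Non-uniqueness of invariant measures}\label{sec:SPDE}

In this section only, we rely on the solution theory of \eqref{eq:SPDE}, through the following known facts.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} On the torus of side $L$, equation \eqref{eq:SPDE} has an invariant measure $\mu_{L,a}$, which is the limit of the measures \eqref{eq:lattice} with $h=0$ as $\eps\to0$ (\cite{GRS} for $d=2$, \cite{HM} for $d=3$). We choose the origin of $a$ in \eqref{eq:SPDE} so that the two parameters agree, up to an error which vanishes as $L\to\infty$. The dynamics is reversible, and the Dirichlet form of $\varphi(f)$ is $\|f\|_{L^2}^2$ (\cite{RZZ} for $d=2$, \cite{ZZ} for $d=3$).
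\item\label{D2} The measures $\mu_{L,a}$ are tight in a weighted Besov space in which \eqref{eq:SPDE} is well posed on $\R^d$. If they converge to $\mu$ along a sequence, then the stationary solutions on the tori converge, in finite-dimensional distributions, to the solution with initial law $\mu$. In particular $\mu$ is invariant (\cite{MW,BDW} for $d=2$, \cite{DHYZ} for $d=3$).
\end{enumerate}
As in \cite{BDW}, let $a_c^{\rm per}$ be the infimum of those $a$ for which the susceptibility of $\mu_{L,a}$ is bounded in $L$.

\begin{corollary}
Let $d\in\{2,3\}$ and $a<a_c^{\rm per}$. Then \eqref{eq:SPDE} has two distinct invariant measures which are translation invariant, are exchanged by $\varphi\mapsto-\varphi$, and have nonzero magnetization.
\end{corollary}

\begin{proof}
Fix $a'\in(a,a_c^{\rm per})$. Choose $L_n\to\infty$ such that the susceptibility of $\mu_{L_n,a'}$ diverges and $\mu_{L_n,a}$ converges to some $\mu$. By \ref{D1} we can choose $\eps_n$ so that, along a subsequence, $\bchi(a')=\infty$ and $\mu$ is a zero-field state at $a$. For this sequence $a_c\geq a'>a$. Point 3 of Theorem \ref{thm:sharp} gives $\E_\mu[\overline\varphi^2]>0$.

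By reversibility and the spectral theorem, the stationary solutions on large tori satisfy
\[
\E|\varphi_t(f_R)-\varphi_0(f_R)|^2\leq2t\|f_R\|_{L^2}^2=2tR^{-d}\|f\|_{L^2}^2 .
\]
By \ref{D2} and the Fatou lemma, so does the stationary solution with law $\mu$. Letting $R\to\infty$, we get $\overline\varphi_t=\overline\varphi_0$ almost surely. Hence the two measures $\mu(\,\cdot\mid\pm\overline\varphi>0)$ are invariant. They are translation invariant, and by the symmetry of $\mu$ their magnetizations are $\pm\E_\mu[\overline\varphi\mid\overline\varphi>0]\neq0$.
\end{proof}

For $d=2$, this corollary and \cite[Theorem 1.1]{BDW} decide the uniqueness of the invariant measure of \eqref{eq:SPDE} at every $a\neq a_c^{\rm per}$.

\end{document}
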